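\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\theoremstyle{plain}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\e{\varepsilon}
\def\vphi{\varphi}
\def\cF{\mathcal{F}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}

\begin{document}
\title{\bf Periodic Data and Conjugacy Classes of\\ $3$-Dimensional Anosov Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which systems of periods, stable multipliers and unstable multipliers occur together for transitive $C^{1+\text{H\"older}}$ Anosov flows on closed $3$-manifolds. It follows that the Teichm\"uller space of a time-preserving conjugacy class is an open and contractible subset of a product of two function spaces. For contact flows we describe it by an explicit inequality, answering a question of Gu--Shi. As an application, every transitive Anosov flow on a $3$-manifold is conjugate, and not only orbit-equivalent, to a volume-preserving one. For a $C^2$ flow there is an infinite-dimensional family of such models of class $C^r$ for every $r<2$, while at most two are $C^2$ unless the flow is a constant-roof suspension. We also classify the flows with a $C^1$ strong stable foliation, which answers a question of Gogolev--Leguil--Rodriguez Hertz in the $C^{1+\text{H\"older}}$ category.
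\end{abstract}

\section{Introduction}

Let $M$ be a closed connected $3$-manifold. A flow is of class $C^r$ if it is so as a map $M\times\RR\to M$, and $C^{1+}$ means $C^r$ for some $r>1$. A flow $\Phi$ is \emph{Anosov} if there is an invariant splitting
\[TM=E^{ss}\oplus \RR X\oplus E^{uu},\]
where $X$ generates $\Phi$, and $E^{ss}$, $E^{uu}$ are exponentially contracted in the future and in the past, respectively. We write $\cF^{ss},\cF^{uu}$ for the strong foliations and $\cF^s,\cF^u$ for the weak ones. The flow is \emph{conservative} if it preserves a volume with positive H\"older density. An \emph{orbit-equivalence} between two flows is a homeomorphism sending oriented orbits to oriented orbits. It is a \emph{conjugacy} if it also preserves time.

A periodic orbit carries three numbers: its period and its two multipliers. By the theorems of Liv\v{s}ic, de la Llave \cite{dL} and Pollicott \cite{Po}, these numbers determine a transitive Anosov flow up to smooth conjugacy within its orbit-equivalence class. The first purpose of this paper is to find the range of this complete invariant. The second is to use the answer to describe all the flows conjugate to a given one.

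Throughout, $\Phi$ is a transitive $C^{1+}$ Anosov flow on $M$.

\subsection{Realization of periodic data}

For a function $g$ and a periodic orbit $\gamma$ of $\Phi$, put $g(\gamma)=\int_\gamma g\,dt$. We identify two H\"older functions when they are cohomologous, that is, when they have the same periodic integrals. Let $P$ denote the topological pressure and
\[\cP=\big\{f:M\to(0,\infty)\ \text{H\"older}\ \big|\ P(-f)=0\big\}.\]
Let $\tau>0$ be H\"older and $f_s,f_u\in\cP$. An Anosov flow $\Psi$ \emph{realizes} $(\tau,f_s,f_u)$ if there is a bi-H\"older orbit-equivalence $H$ from $\Phi$ to $\Psi$ such that each periodic orbit $H(\gamma)$ has period $\tau(\gamma)$ and multipliers of moduli $e^{-f_s(\gamma)}$ and $e^{f_u(\gamma)}$. Every $C^{1+}$ Anosov flow orbit-equivalent to $\Phi$ realizes such a triple.

Fix a small $\e_0>0$. A \emph{rectangle} is a triple $R=(x;y,z)$ with $y\in\cF^{ss}(x)$ and $z\in\cF^{uu}(x)$ at leaf distances in $(0,\e_0]$ from $x$. Let $t^-\ge0$ be the time needed for the arc $[x,y]$ to reach length $\e_0$ in the past, and $t^+\geq 0$ the time needed for $[x,z]$ to do so in the future. Put $|R|=t^-+t^+$ and
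\[g^-(R)=\int_{-t^-}^0g(\Phi^tx)\,dt,\qquad g^+(R)=\int_0^{t^+}g(\Phi^tx)\,dt,\qquad g(R)=g^-(R)+g^+(R).\]
The multipliers prescribe the lengths of the two sides of $R$, and hence its size:
\[a(R)=e^{-f_s^-(R)},\qquad b(R)=e^{-f_u^+(R)},\qquad \ell(R)=\max\{a(R),b(R)\}.\]
The periods prescribe the \emph{temporal distance} $\Delta_\tau(R)$. This is the time gap left by a circuit around $R$ along strong leaves when time is measured by $\tau\,dt$; see \eqref{eq Delta}. We compare the two through the exponent
\[\kappa(\tau;f_s,f_u)=\sup\Big\{\kappa\ge0\ \Big|\ \sup_R|\Delta_\tau(R)|\,\ell(R)^{-\kappa}<\infty\Big\}\in[0,\infty].\]

\begin{theoalph}\label{thm real}
The triple $(\tau,f_s,f_u)$ is realized by a $C^{1+}$ Anosov flow on $M$ if and only if
\[\kappa(\tau;f_s,f_u)>1.\]
The flow is then unique up to $C^{1+}$ conjugacy, and it is conservative if and only if $f_s=f_u$.
\end{theoalph}

\begin{remark}
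Cawley \cite{C} realized arbitrary stable and unstable multipliers for Anosov diffeomorphisms of the $2$-torus, using transverse measures as coordinates. Asaoka \cite{A} brought this method to flows. Gu and Shi \cite[Theorem A]{GS} realized every pair $(f_s,f_u)$ in the orbit-equivalence class of $\Phi$, without control of the periods. Keeping the periods, they could prescribe one of the two multipliers when a strong foliation is $C^1$ \cite[Theorem F]{GS}.

Our two transverse coordinates are those of Cawley and Asaoka. The new step is the construction of the time coordinate, which needs no regularity of the strong foliations. It rests on Lemma \ref{lem smoothing}, a two-dimensional relative of the sewing lemma \cite{Gu}. The use of $\Delta_\tau$ as a finitely additive function of rectangles comes from the theory of cross ratios, see \cite{Ham}.
\end{remark}

One can eliminate the multipliers and characterize the marked length spectra. Let $\mu_R$ be the normalized time measure on the orbit segment $\Phi^{[-t^-,t^+]}(x)$. For an invariant probability measure $\mu$, with entropy $h_\mu$, set
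\[\delta_\tau(\mu)=\liminf_{|R|\to\infty,\ \mu_R\to\mu}\frac{-\log|\Delta_\tau(R)|}{|R|}.\]

\begin{coralph}\label{cor length}
A positive H\"older function $\tau$ gives the periods of a $C^{1+}$ Anosov flow orbit-equivalent to $\Phi$ if and only if $\delta_\tau(\mu)>\frac12h_\mu$ for every invariant probability measure $\mu$.
\end{coralph}

\subsection{The Teichm\"uller space of a conjugacy class}

Consider pairs $(\Psi,H)$, where $\Psi$ is a $C^{1+}$ Anosov flow and $H$ is a conjugacy from $\Phi$ to $\Psi$. Identify $(\Psi,H)$ with $(\Psi',H')$ when $H'\circ H^{-1}$ is a $C^{1+}$ diffeomorphism. The quotient is the \emph{Teichm\"uller space} $\cT(\Phi)$. The multipliers embed it in $\cP\times\cP$. Put
\[L(f',f)=\sup_\gamma\frac{f'(\gamma)}{f(\gamma)},\]
and give $\cP$ the metric $\log\max\{L(f',f),L(f,f')\}$. Its topology is that of uniform convergence of the periodic Lyapunov exponents.

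\begin{theoalph}\label{thm teich}
The multipliers identify $\cT(\Phi)$ with
\[\big\{(f_s,f_u)\in\cP\times\cP\ \big|\ \kappa(1;f_s,f_u)>1\big\}.\]
This set is open and contractible. It is all of $\cP\times\cP$ if and only if $\Phi$ is a suspension with constant roof.
\end{theoalph}

So the periods of a $C^{1+}$ flow impose no local restriction on its multipliers. By contrast, Gogolev, Leguil and Rodriguez Hertz \cite{GLRH} proved that a generic $C^\infty$ transitive Anosov flow is locally rigid among $C^\infty$ flows: every nearby flow conjugate to it is smoothly conjugate to it.

\subsection{Conservative models and the $C^2$ threshold}

Asaoka \cite{A} proved that $\Phi$ is orbit-equivalent to a conservative flow. We show that this can be done without changing any period.

\begin{theoalph}\label{thm volume}
Every transitive $C^{1+}$ Anosov flow $\Phi$ on a closed $3$-manifold is conjugate to a conservative $C^{1+}$ Anosov flow. If $\Phi$ is $C^2$, then for every $1<r<2$ the conservative $C^r$ Anosov flows conjugate to $\Phi$ form an infinite-dimensional subset of $\cT(\Phi)$.
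\end{theoalph}

The bound $r<2$ is optimal. Recall that $\Phi$ has two SRB measures, one for each direction of time.

\begin{theoalph}\label{thm rigid}
Let $H$ be a conjugacy between transitive $C^2$ Anosov flows $\Phi$ and $\Psi$ on $3$-manifolds which are not suspensions with constant roof. Then $H$ carries one of the SRB measures of $\Phi$ to one of the SRB measures of $\Psi$. At most two points of $\cT(\Phi)$ are represented by conservative $C^2$ flows. If both flows are conservative, then $H$ is a $C^{1+}$ diffeomorphism.
\end{theoalph}

\begin{remark}
For conservative $C^r$ flows with $r>2$, the last assertion is the rigidity theorem of Gogolev and Rodriguez Hertz \cite{GRH}, which extends the contact case of Feldman and Ornstein \cite{FO}. Theorems \ref{thm volume} and \ref{thm rigid} show that this rigidity persists at $r=2$, and that it fails for every $r<2$ in the conjugacy class of every transitive $C^2$ Anosov flow. For dissipative flows of class at least $C^3$, finer conclusions are obtained in \cite{GLRH}. We do not determine the optimal regularity of an individual point of $\cT(\Phi)$.
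\end{remark}

\subsection{Flows with a $C^1$ strong foliation}

Let $\alpha$ be the H\"older $1$-form with $\alpha(X)=1$ and kernel $E^{ss}\oplus E^{uu}$. We call $\Phi$ \emph{contact} if the distributional derivative $d\alpha$ is a nowhere vanishing H\"older $2$-form. This notion is invariant under $C^{1+}$ conjugacy, and it includes the Anosov Reeb flows of smooth contact forms. In \cite[Question 2.9]{GLRH} it is asked for a classification of the flows with a $C^1$ strong stable foliation. A partial answer is given in \cite{GS}.

\begin{theoalph}\label{thm C1}
Suppose that $\Phi$ is not a suspension with constant roof. The following are equivalent.
\begin{enumerate}
\item The local holonomies of $\cF^{ss}$ between weak unstable leaves are uniformly Lipschitz.
\item The foliation $\cF^{ss}$ is $C^{1+}$.
\item $\Phi$ is conjugate to a contact $C^{1+}$ Anosov flow, by a conjugacy which preserves the unstable multipliers.
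\end{enumerate}
The contact flow is unique up to $C^{1+}$ conjugacy.
\end{theoalph}

Gu and Shi ask whether a contact flow is conjugate to a flow with both multipliers prescribed \cite[Remark 1.7]{GS}. Here is the answer.

\begin{coralph}\label{cor contact}
Let $\Phi$ be contact, and let $\lambda\in\cP$ be its unstable expansion rate. Then
\[\cT(\Phi)=\Big\{(f_s,f_u)\in\cP\times\cP\ \Big|\ \frac1{L(f_s,\lambda)}+\frac1{L(f_u,\lambda)}>1\Big\}.\]
\end{coralph}

The inequality always holds when $f_u=\lambda$. Hence the flows in Theorem \ref{thm C1} are parametrized by a contact flow together with an arbitrary $f_s\in\cP$.

\begin{remark}
Let $g_0,g_1,g_2$ be hyperbolic metrics on a closed surface, and let $d_{\rm Th}$ be Thurston's asymmetric distance \cite{Th}. By Corollary \ref{cor contact}, there is a $C^{1+}$ Anosov flow whose periods, stable multipliers and unstable multipliers come from the lengths of $g_0$, $g_1$ and $g_2$ exactly when
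\[e^{-d_{\rm Th}(g_0,g_1)}+e^{-d_{\rm Th}(g_0,g_2)}>1.\]
The cases $g_0=g_1$ and $g_0=g_2$ are given by the quasi-Fuchsian flows of Ghys \cite{Gh}. The proof of Theorem \ref{thm C1} identifies the temporal distance with the SRB measure. Related ideas appear in the work of Ceki\'c and Paternain on resonant forms \cite{CP}, and in Marty's construction of Reeb flows from Gibbs measures \cite{Ma}.
\end{remark}

\medskip
\noindent{\bf Organization of this paper:}
Section \ref{sec prelim} collects facts on temporal distances and transverse measures, and two lemmas on pressure. Section \ref{sec real} proves Theorem \ref{thm real}. Section \ref{sec teich} proves Theorem \ref{thm teich} and Corollary \ref{cor length}. Section \ref{sec threshold} proves Theorems \ref{thm volume} and \ref{thm rigid}. Section \ref{sec C1} proves Theorem \ref{thm C1} and Corollary \ref{cor contact}.

\section{Preliminaries}\label{sec prelim}

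We write $A\lesssim B$ when $A\le CB$ with $C$ independent of the points and rectangles involved, and $A\asymp B$ when also $B\lesssim A$.

\subsection{Anosov flows}

After a $C^r$ change of coordinates, a $C^r$ flow is generated by a $C^r$ vector field \cite{Ha}. We assume this for $\Phi$ and use an adapted metric. The infinitesimal rates $\lambda^s$ and $\lambda^u$ of contraction along $E^{ss}$ and expansion along $E^{uu}$ are then positive H\"older functions. The following facts are standard; see \cite{FH,KH} and \cite[Section 2]{GS}.

\begin{itemize}
\item The splitting is H\"older and the weak foliations are $C^{1+}$. If $\Phi$ is $C^2$, the weak bundles are $C^1$ \cite{HPS}.
\item Conjugacies between $C^{1+}$ Anosov flows are bi-H\"older. Orbit-equivalences become bi-H\"older after an adjustment along the orbits.
\item (Bounded distortion.) The integrals of a H\"older function along two orbit segments which stay close differ by a bounded amount. In particular, the sides of a rectangle satisfy
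\begin{equation}\label{eq sides}
d(x,y)\asymp e^{-(\lambda^s)^-(R)},\qquad d(x,z)\asymp e^{-(\lambda^u)^+(R)}.
\end{equation}
Changing $\e_0$ changes $t^\pm$ and $g^\pm(R)$ by bounded amounts.
\item We have $P(-g)=\sup_\mu(h_\mu-\int g\,d\mu)$. A positive H\"older function $f$ has a unique multiple $cf\in\cP$, and $c$ is the exponential growth rate of $\#\{\gamma\mid f(\gamma)\le T\}$. Distinct elements $f,f'$ of $\cP$ have distinct equilibrium states, so $P(-(f+f')/2)<0$. The functions $\lambda^s,\lambda^u$ belong to $\cP$, and their equilibrium states are the two SRB measures \cite{BR}.
\end{itemize}

Every orbit segment is shadowed by a periodic orbit which is longer by a bounded amount. So for positive H\"older functions $f,f'$ there is $C$ such that
\begin{equation}\label{eq compare}
\int_0^Tf'(\Phi^tx)\,dt\le L(f',f)\int_0^Tf(\Phi^tx)\,dt+C,\qquad \forall x\in M,\ T\ge0.
\end{equation}

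\begin{theorem}[\cite{dL,Po}]\label{thm dL}
A conjugacy between transitive $C^{1+}$ Anosov flows on $3$-manifolds which preserves the unstable multipliers is a uniformly $C^{1+}$ diffeomorphism along weak unstable leaves. If it preserves both multipliers, it is a $C^{1+}$ diffeomorphism.
\end{theorem}

\subsection{The temporal distance}

Let $g$ be H\"older. If $q$ lies in the local weak stable leaf of $p$, with $\Phi^\sigma q\in\cF^{ss}_{\rm loc}(p)$, put
\[S_g(p,q)=\lim_{T\to\infty}\Big(\int_0^Tg(\Phi^tp)\,dt-\int_0^{T+\sigma}g(\Phi^tq)\,dt\Big).\]
If $q$ lies in the local weak unstable leaf of $p$, with $\Phi^\sigma q\in\cF^{uu}_{\rm loc}(p)$, put
\[U_g(p,q)=\lim_{T\to\infty}\Big(\int_{-T+\sigma}^0g(\Phi^tq)\,dt-\int_{-T}^0g(\Phi^tp)\,dt\Big).\]
These functions are H\"older in $(p,q)$, and they are $O(d(p,q))$ if $g$ is Lipschitz. They are additive along paths in the leaves. For $q=\Phi^tp$, both equal the integral of $g$ from $p$ to $q$.

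For a rectangle $R=(x;y,z)$, choose $w\in\cF^u_{\rm loc}(y)\cap\cF^s_{\rm loc}(z)$ and define
\begin{equation}\label{eq Delta}
\Delta_g(R)=S_g(x,y)+U_g(y,w)+S_g(w,z)+U_g(z,x).
\end{equation}
This number is unchanged when a corner slides along its orbit. It is thus attached to an oriented quadrilateral of orbits bounded by four weak leaves, and $\Delta_g(\Phi^tR)=\Delta_g(R)$ for $-t^-\le t\le t^+$. It is additive when the quadrilateral is cut by a weak leaf, and it depends only on the cohomology class of $g$.

For $g=1$ we obtain the usual temporal distance,
\begin{equation}\label{eq alpha}
\Delta_1(R)=\oint_{\partial R}\alpha ,
\end{equation}
where $\partial R$ is the boundary of the quadrilateral drawn on a local transversal. By Plante \cite{Pl}, $\Delta_1\equiv0$ if and only if $\Phi$ is a suspension with constant roof.

We record two properties of $\kappa$. First, \eqref{eq compare} gives
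\begin{equation}\label{eq mono}
\kappa(\tau;f_s',f_u')\ \ge\ \frac{\kappa(\tau;f_s,f_u)}{\max\{L(f'_s,f_s),L(f'_u,f_u)\}}.
\end{equation}
Second, let $f_s=f_u=\vphi$. Then $\ell(R)\ge e^{-\vphi(R)/2}$, with equality after replacing $R$ by a suitable $\Phi^tR$. This replacement changes neither $\Delta_\tau(R)$ nor $\vphi(R)$. Hence
\begin{equation}\label{eq diag}
\kappa(\tau;\vphi,\vphi)=\sup\big\{\kappa\ \big|\ |\Delta_\tau(R)|\lesssim e^{-\kappa\vphi(R)/2}\big\}.
\end{equation}

\subsection{Transverse measures}

\begin{theorem}[\cite{A}, see also {\cite[Section 2.3]{GS}}]\label{thm measures}
Let $f_u\in\cP$. The leaves of $\cF^{uu}$ carry locally finite non-atomic measures $\nu^u$ of full support such that every holonomy $h$ of $\cF^s$ between strong unstable arcs satisfies
\[\frac{d(h^*\nu^u)}{d\nu^u}(z)=e^{S_{f_u}(z,h(z))}.\]
\end{theorem}

Reversing time, $f_s\in\cP$ gives measures $\nu^s$ on the leaves of $\cF^{ss}$, whose derivatives under holonomies of $\cF^u$ are $e^{-U_{f_s}(y,h(y))}$. By compactness, arcs of length $\e_0$ have measure bounded above and below. Applying the flow and bounded distortion, we get
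\begin{equation}\label{eq nu}
\nu^s([x,y])\asymp a(R),\qquad \nu^u([x,z])\asymp b(R).
\end{equation}

\subsection{Two lemmas on pressure}

The first lemma says that finitely many elements of $\cP$ almost have a common lower bound in $\cP$. It is responsible for the contractibility of $\cT(\Phi)$ and for the existence of conservative models.

\begin{lemma}\label{lem meet}
Let $g_1,\dots,g_N$ be positive H\"older functions with $P(-g_i)<0$. There are a positive $C^\infty$ function $\vphi$ with $P(-\vphi)<0$ and a constant $C$ such that
\[\int_0^T\vphi(\Phi^tx)\,dt\le\int_0^Tg_i(\Phi^tx)\,dt+C,\qquad\forall x\in M,\ T\geq 0,\ 1\le i\le N.\]
Consequently, given $f_1,\dots,f_N\in\cP$ and $\e>0$, there is a $C^\infty$ function $\vphi\in\cP$ with $L(\vphi,f_i)\le1+\e$ for all $i$.
\end{lemma}

\begin{proof}
Put $G_n(x)=\min_i\int_0^ng_i(\Phi^tx)\,dt$. The function $G_n/n$ is bounded above by a time average of each $g_i$, so it satisfies the displayed inequality. We show that $P(-G_n/n)<0$ for large $n$.

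Fix a small $\delta>0$ and let $E_n$ be a maximal $(n,\delta)$-separated set for the flow. As $P(-g_i)<0$, there is $c>0$ such that $\sum_{x\in E_n}e^{-G_n(x)}\le Ne^{-cn}$ for large $n$. Take a Borel partition $\mathcal A=\{A_x\}_{x\in E_n}$ with $A_x$ inside the $(n,\delta)$-Bowen ball of $x$. The oscillation of $G_n$ on $A_x$ is at most a constant $C_0$ independent of $n$.

Two orbits which stay $2\delta$-close for all time differ by a small time shift. By Bowen's theorem on entropy-expansive maps \cite{Bo}, the partition $\mathcal A$ therefore computes the entropy of $\Phi^n$. So $nh_\mu\le H_\mu(\mathcal A)$ for every invariant $\mu$, and Jensen's inequality gives
\[nh_\mu-\int G_n\,d\mu\le C_0+\log\sum_{x\in E_n}e^{-G_n(x)}\le C_0+\log N-cn.\]
This is negative for large $n$. Fix such an $n$, and let $\vphi\le G_n/n$ be a smooth function uniformly close to $G_n/n$.

For the last statement take $g_i=(1+\e)f_i$, and multiply $\vphi$ by the constant, smaller than $1$, which puts it in $\cP$.
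\end{proof}

\begin{lemma}\label{lem vanish}
Let $\vphi$ be a positive H\"older function with $P(-\vphi)<0$. If $|\Delta_1(R)|\lesssim(1+|R|)e^{-\vphi(R)}$ for all rectangles, then $\Delta_1\equiv0$.
\end{lemma}

\begin{proof}
By additivity it suffices to treat a rectangle $R$ with sides much shorter than $\e_0$. For large $T$, cut $[x,z]$ into arcs $[x_i,x_{i+1}]$ whose images under $\Phi^T$ have length between $\e_0/2$ and $\e_0$. This cuts $R$ into rectangles $R_i$ based at $x_i$, with $t^+=T+O(1)$ and with $t^-$ bounded in terms of $R$. The points $x_i$ are $(T,\e_0/4)$-separated. Therefore
\[|\Delta_1(R)|\le\sum_i|\Delta_1(R_i)|\le C(R)\,T\sum_i\exp\Big(-\int_0^T\vphi(\Phi^tx_i)\,dt\Big).\]
The right side tends to $0$ as $T\to\infty$, because $P(-\vphi)<0$.
\end{proof}

\section{Realization of Periodic Data}\label{sec real}

In this section we prove Theorem \ref{thm real}. We keep the topological flow and build a new smooth structure around it. The following lemma will provide the time coordinate.

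\subsection{A smoothing lemma}

\begin{lemma}\label{lem smoothing}
Let $1<r<2$, and let $Q'\Subset Q\subset\RR^2$ be open squares. Let $\omega:Q\times Q\to\RR$ be continuous, and suppose that
\[\delta\omega(p,q,o):=\omega(p,q)+\omega(q,o)-\omega(p,o)=O\big({\rm diam}\{p,q,o\}^r\big).\]
Then there are a continuous function $u$ and a $C^{r-1}$ one-form $A$ on $Q'$ such that
\begin{equation}\label{eq smoothing}
\omega(p,q)=u(q)-u(p)+A(p)(q-p)+O(|q-p|^r),\qquad \forall p,q\in Q'.
\end{equation}
\end{lemma}

\begin{proof}
The hypothesis gives $\omega(p,p)=0$ and $\omega(p,q)+\omega(q,p)=O(|q-p|^r)$. We may thus replace $\omega$ by its antisymmetric part. Let $\rho$ be a smooth probability density supported in the unit disk. For $j\ge j_0$, with $j_0$ large, let $\rho_j^p$ be the probability measure with density $4^j\rho(2^j(\cdot-p))$. Define
\[\omega_j(p,q)=\iint\omega\,d\rho_j^p\,d\rho_j^q,\qquad u_j(p)=\iint\omega\,d\rho_j^p\,d\rho_{j+1}^p,\qquad m_j(p)=\int\omega(v,p)\,d\rho^p_j(v),\]
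\[\beta_j(p,q)=\omega_{j+1}(p,q)-\omega_j(p,q)-u_j(q)+u_j(p).\]
The functions $\omega_j$ and $\beta_j$ are smooth, and they vanish on the diagonal by antisymmetry.

Observe that $\beta_j(p,q)$ is the integral of
\[\omega(v',w')-\omega(v,w)-\omega(w,w')+\omega(v,v')=\delta\omega(v,v',w')-\delta\omega(v,w,w')\]
against $d\rho_j^p(v)\,d\rho_{j+1}^p(v')\,d\rho_j^q(w)\,d\rho^q_{j+1}(w')$. Differentiating the densities, we obtain
\begin{equation}\label{eq beta}
|D^k\beta_j(p,q)|\lesssim2^{j(k-r)}\qquad\text{for }|q-p|\le2^{-j},\ k=0,1,2.
\end{equation}
Put $A_j(p)=\partial_q\beta_j(p,q)|_{q=p}$. Then $|A_j|\lesssim2^{j(1-r)}$ and $|DA_j|\lesssim2^{j(2-r)}$. So the form
\[A(p)=\partial_q\omega_{j_0}(p,q)|_{q=p}+\sum_{j\ge j_0}A_j(p)\]
is $C^{r-1}$.

Next, the bound on $\delta\omega$ gives $u_j=m_j-m_{j+1}+O(2^{-jr})$, and $m_j\to0$ uniformly by continuity of $\omega$. Hence $u=\sum_{j\ge j_0}u_j$ converges uniformly, and
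\[\sum_{j\ge n}u_j=m_n+O(2^{-nr}).\]

It remains to check \eqref{eq smoothing}. We may assume $2^{-n-1}<|q-p|\le2^{-n}$ with $n\ge j_0$. Using the bound on $\delta\omega$ twice and then telescoping, we find
\begin{align*}
\omega(p,q)&=\omega_n(p,q)+m_n(q)-m_n(p)+O(2^{-nr})\\
&=\omega_{j_0}(p,q)+\sum_{j_0\le j<n}\beta_j(p,q)+u(q)-u(p)+O(2^{-nr}).
\end{align*}
Replace $\omega_{j_0}$ and each $\beta_j$ by its linear part in $q-p$. By \eqref{eq beta}, the total error is $O(\sum_{j<n}2^{j(2-r)}4^{-n})=O(2^{-nr})$. The missing terms $\sum_{j\ge n}A_j(p)(q-p)$ are also $O(2^{-nr})$.
\end{proof}

\subsection{The construction of the flow}

We keep track of the regularity, since it is needed for Theorem \ref{thm volume}.

\begin{proposition}\label{prop construct}
Let $1<r<2$. Suppose that, for all rectangles $R=(x;y,z)$,
\begin{gather}
|\Delta_\tau(R)|\lesssim\ell(R)^r,\label{eq hyp time}\\
|\Delta_{f_s}(R)|+|S_{f_s}(x,y)|\lesssim a(R)^{r-1},\qquad|\Delta_{f_u}(R)|+|U_{f_u}(x,z)|\lesssim b(R)^{r-1}.\label{eq hyp space}
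\end{gather}
Then $(\tau,f_s,f_u)$ is realized by a $C^r$ Anosov flow $\Psi$ on $M$. If $\tau=1$, the orbit-equivalence is a conjugacy. If $f_s=f_u$, the flow $\Psi$ is conservative.
\end{proposition}

\begin{proof}
Let $\Psi$ be the continuous flow obtained from $\Phi$ by measuring time with $\tau\,dt$. We construct a $C^r$ atlas in which $\Psi$ acts by translations. All the flow boxes below are much smaller than $\e_0$.

\smallskip\noindent\emph{Step 1: the transverse coordinates.}
Fix $p\in M$. For $q$ near $p$, let
\[y(q)=\cF^{ss}_{\rm loc}(p)\cap\cF^u_{\rm loc}(q),\qquad z(q)=\cF^{uu}_{\rm loc}(p)\cap\cF^s_{\rm loc}(q).\]
Orient the two strong leaves of $p$. Let $\xi(q)$ be the signed $\nu^s$-measure of $[p,y(q)]$, and $\eta(q)$ the signed $\nu^u$-measure of $[p,z(q)]$. The map $\zeta=(\xi,\eta)$ is constant on local orbits. By \eqref{eq sides} and \eqref{eq nu}, it is bi-H\"older from a small smooth transversal through $p$ onto a neighborhood of $0\in\RR^2$. Let $\sigma$ be its inverse, defined on a square $Q$. Local holonomies have bounded derivatives in Theorem \ref{thm measures}. So a rectangle in this box has coordinate sides comparable to $a(R)$ and $b(R)$.

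Consider an overlapping box centered at $\tilde p$. Then $\tilde\eta$ is a function of $\eta$, with derivative $\pm e^{S_{f_u}(z,hz)}$, where $h$ is the weak stable holonomy from $\cF^{uu}_{\rm loc}(p)$ to $\cF^{uu}_{\rm loc}(\tilde p)$. For two points $z,z'$, let $R$ be the quadrilateral with corners $z,hz,hz',z'$. By \eqref{eq Delta},
\[S_{f_u}(z,hz)-S_{f_u}(z',hz')=\Delta_{f_u}(R)+U_{f_u}(z,z')-U_{f_u}(hz,hz').\]
By \eqref{eq hyp space}, this is $O(|\eta(z)-\eta(z')|^{r-1})$. Hence $\eta\mapsto\tilde\eta$ is a $C^r$ diffeomorphism. The same holds for $\xi\mapsto\tilde\xi$.

\smallskip\noindent\emph{Step 2: the time coordinate.}
For nearby points $q,q'$ put
\[\Omega(q,q')=S_\tau(q,v)+U_\tau(v,q'),\qquad v\in\cF^s_{\rm loc}(q)\cap\cF^u_{\rm loc}(q').\]
This does not depend on the choice of $v$ on its local orbit, and it does not refer to any chart. Let $\omega(\zeta,\zeta')=\Omega(\sigma(\zeta),\sigma(\zeta'))$ on $Q\times Q$.

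Take $\zeta_i=(\xi_i,\eta_i)$ for $i=1,2,3$. Since $S_\tau$ and $U_\tau$ are additive, $\delta\omega(\zeta_1,\zeta_2,\zeta_3)$ is the value of $\Delta_\tau$ on the quadrilateral with corners
\[(\xi_3,\eta_1),\quad(\xi_2,\eta_1),\quad(\xi_2,\eta_2),\quad(\xi_3,\eta_2).\]
By \eqref{eq hyp time}, Lemma \ref{lem smoothing} applies to $\omega$. It gives $u$ and $A$ on a smaller square. Define
\[t(q)=u(\zeta)+\int_0^s\tau\big(\Phi^{s'}\sigma(\zeta)\big)\,ds'\qquad\text{for }q=\Phi^s\sigma(\zeta).\]
Then $(\xi,\eta,t)$ is a chart in which $\Psi$ is translation in $t$. It is bi-H\"older, because $u$ is H\"older by \eqref{eq smoothing}. Moreover \eqref{eq smoothing} becomes
\begin{equation}\label{eq Omega}
\Omega(q,q')=t(q')-t(q)+A(\zeta)(\zeta'-\zeta)+O(|\zeta'-\zeta|^r),
\end{equation}
where $\zeta=\zeta(q)$ and $\zeta'=\zeta(q')$.

On the overlap of two charts, $\tilde t-t$ is locally a function $G$ of $\zeta$. Write \eqref{eq Omega} in both charts and subtract. As $\zeta\mapsto\tilde\zeta$ is $C^r$, we get
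\[G(\zeta')-G(\zeta)=\big(A(\zeta)-\tilde A(\tilde\zeta)D\tilde\zeta(\zeta)\big)(\zeta'-\zeta)+O(|\zeta'-\zeta|^r).\]
So $G$ is differentiable with $C^{r-1}$ derivative. The transition maps
\[(\xi,\eta,t)\longmapsto\big(\tilde\xi(\xi),\tilde\eta(\eta),t+G(\xi,\eta)\big)\]
are therefore $C^r$. Finitely many of these charts form a $C^r$ atlas, and $\Psi$ is a $C^r$ flow in it.

\smallskip\noindent\emph{Step 3: hyperbolicity and periodic data.}
The lines spanned by $\partial_\xi$ and $\partial_\eta$ define a continuous invariant splitting of the normal bundle of the orbits. Follow the orbit from $q$ to $\Phi^Tq$ through successive charts. By additivity of $S_{f_u}$ and $U_{f_s}$, the derivatives on the two lines have moduli
\[\exp\Big(-\int_0^Tf_s(\Phi^sq)\,ds+O(1)\Big)\quad\text{and}\quad\exp\Big(\int_0^Tf_u(\Phi^sq)\,ds+O(1)\Big).\]
Thus the linear Poincar\'e flow is uniformly hyperbolic, and $\Psi$ is Anosov. For a closed orbit $\gamma$ we use the same chart at both ends, and the terms $O(1)$ cancel. So the multipliers have moduli $e^{-f_s(\gamma)}$ and $e^{f_u(\gamma)}$. The period is $\tau(\gamma)$ by definition of $\Psi$.

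If $f_s=f_u=\vphi$, consider
\[\exp\big(S_\vphi(z(q),q)-U_\vphi(y(q),q)\big)\,|d\xi\,d\eta\,dt|.\]
By the formulas for the derivatives in Step 1, this volume does not depend on the chart. Its density is positive, H\"older and independent of $t$. So $\Psi$ is conservative.

Finally, the $C^r$ atlas is compatible with a $C^\infty$ structure. Since $\dim M=3$, the resulting manifold is diffeomorphic to $M$ \cite{Mu}. We transport $\Psi$ to $M$ by such a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm real}]
Suppose $\kappa(\tau;f_s,f_u)>1$. Then \eqref{eq hyp time} holds for $r$ close to $1$. The left sides in \eqref{eq hyp space} are bounded by positive powers of $d(x,y)$ and $d(x,z)$, respectively. By \eqref{eq sides}, these distances are bounded by positive powers of $a(R)$ and $b(R)$. So \eqref{eq hyp space} also holds for $r$ close to $1$, and Proposition \ref{prop construct} applies.

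Conversely, let a $C^{1+}$ flow $\Psi$ realize the triple through $H$. Write $H(\Phi^tx)=\Psi^{c(x,t)}(Hx)$. By the Liv\v{s}ic theorem, the H\"older cocycle $c$ is cohomologous to the integral of $\tau$. The transfer function cancels in \eqref{eq Delta}. Hence, for small $R$, the number $\Delta_\tau(R)$ is the usual temporal distance of $\Psi$ on the quadrilateral $H(R)$.

Likewise, the stable and unstable Jacobian cocycles of $\Psi$ pull back to cocycles cohomologous to the integrals of $-f_s$ and $f_u$. The map $H$ sends arcs of a fixed small length to arcs whose transverse length is bounded above and below. By bounded distortion for $\Psi$, the quadrilateral $H(R)$, drawn on a smooth transversal, has sides comparable to $a(R)$ and $b(R)$.

The form $\alpha_\Psi$ is $\theta$-H\"older for some $\theta>0$. In local coordinates it differs along $\partial H(R)$ from a constant, hence exact, form by $O(\ell(R)^\theta)$. The loop has length $O(\ell(R))$. So \eqref{eq alpha} gives $|\Delta_\tau(R)|\lesssim\ell(R)^{1+\theta}$. For rectangles that are not small this bound is trivial. Thus $\kappa>1$.

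Two flows realizing the same triple are conjugate by the Liv\v{s}ic theorem, and the conjugacy is $C^{1+}$ by Theorem \ref{thm dL}. If $f_s=f_u$, the flow is conservative by Proposition \ref{prop construct}. Conversely, the return maps of a conservative flow have determinant $\pm1$ at periodic points, so $f_s=f_u$.
\end{proof}

\section{The Teichm\"uller Space}\label{sec teich}

\begin{proof}[Proof of Theorem \ref{thm teich}]
The map $\cT(\Phi)\to\cP\times\cP$ is injective by Theorem \ref{thm dL}. Its image is given by Theorem \ref{thm real} with $\tau=1$. The image contains $(\lambda^s,\lambda^u)$, and it is open by \eqref{eq mono}.

\smallskip\noindent\emph{Contractibility.}
Let $K\subset\cT(\Phi)$ be compact. By \eqref{eq mono} there is $\e>0$ such that $\kappa(1;f_s,f_u)>(1+\e)^2$ on $K$. Choose $f_1,\dots,f_N\in\cP$ such that both coordinates of each point of $K$ lie within $\log(1+\e)$ of this finite set. Lemma \ref{lem meet} gives $\vphi\in\cP$ with
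\[L(\vphi,f_s)\le(1+\e)^2,\qquad L(\vphi,f_u)\le(1+\e)^2,\qquad\forall(f_s,f_u)\in K.\]
For $f\in\cP$ and $0\le t\le1$, let $f^t$ be the multiple of $(1-t)f+t\vphi$ which lies in $\cP$. The normalizing factor depends continuously on $(f,t)$, and it is at most $1$ by convexity of the pressure. Hence $L(f_s^t,f_s)$ and $L(f_u^t,f_u)$ are at most $(1+\e)^2$ on $K$. By \eqref{eq mono}, the homotopy $(f_s^t,f_u^t)$ stays in $\cT(\Phi)$. It contracts $K$ to the point $(\vphi,\vphi)$. So $\cT(\Phi)$ is weakly contractible.

Now norm the cohomology classes of H\"older functions by $\sup_\gamma|g(\gamma)|/|\gamma|$, where $|\gamma|$ is the period. The classes of positive functions form an open convex cone, by \eqref{eq compare} and time averaging. Radial projection identifies $\cP$ with the slice $\{f(\gamma_0)=1\}$ of this cone, for a fixed periodic orbit $\gamma_0$. Thus $\cT(\Phi)$ is homeomorphic to an open subset of a normed space. For such spaces weak contractibility implies contractibility \cite{Pa}.

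\smallskip\noindent\emph{The case $\cT(\Phi)=\cP\times\cP$.}
For a suspension with constant roof, $\Delta_1\equiv0$ and $\kappa=\infty$. Conversely, assume $\cT(\Phi)=\cP\times\cP$. Take disjoint horseshoes $\Lambda_1,\Lambda_2$, both of entropy at least $c>0$. Take smooth $\chi_1,\chi_2\ge0$ with $\chi_1+\chi_2=1$ and $\chi_i=0$ on $\Lambda_i$. For large $N$, let
\[\vphi_i=c_i(1+N\chi_i)\in\cP .\]
Since $\vphi_i=c_i$ on $\Lambda_i$ and $P(-\vphi_i)=0$, we have $c_i\ge c$. So $\vphi_1+\vphi_2\ge cN$. By \eqref{eq diag}, $|\Delta_1(R)|\lesssim e^{-\vphi_i(R)/2}$ for $i=1,2$. The geometric mean of these bounds gives $|\Delta_1(R)|\lesssim e^{-cN|R|/4}$. When $cN/4>h_{\rm top}(\Phi)$, Lemma \ref{lem vanish} shows that $\Delta_1\equiv0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor length}]
Suppose that $(\tau,f_s,f_u)$ is realized. By Theorem \ref{thm real}, Lemma \ref{lem meet} and \eqref{eq mono}, there is $\vphi\in\cP$ with $\kappa(\tau;\vphi,\vphi)>1$. By \eqref{eq diag},
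\[\delta_\tau(\mu)>\tfrac12\int\vphi\,d\mu\ge\tfrac12h_\mu.\]

Conversely, assume $2\delta_\tau(\mu)>h_\mu$ for all $\mu$. The entropy is upper semicontinuous, so
\[h_\mu=\inf_g\Big(P(-g)+\int g\,d\mu\Big),\]
where $g$ ranges over continuous functions \cite[Theorem 9.12]{W}. Hence for each $\mu$ there is a H\"older function $g_\mu$ with $P(-g_\mu)<0$ and $\int g_\mu\,d\mu<2\delta_\tau(\mu)$. Its integrals against invariant measures are uniformly positive. Replacing it by a long time average, we may assume $g_\mu>0$.

By definition of $\delta_\tau$, there are $\e_\mu>0$ and a neighborhood $W_\mu$ of $\mu$, in the space of all probability measures, such that
\[|\Delta_\tau(R)|\le e^{-(1+\e_\mu)g_\mu(R)/2}\qquad\text{when $\mu_R\in W_\mu$ and $|R|$ is large.}\]
Finitely many $W_\mu$ cover the invariant measures, and their union contains $\mu_R$ when $|R|$ is large. Apply Lemma \ref{lem meet} to the corresponding functions $g_\mu$, and scale the result down into $\cP$. We obtain $\vphi\in\cP$ and $\e>0$ with $|\Delta_\tau(R)|\lesssim e^{-(1+\e)\vphi(R)/2}$. So $\kappa(\tau;\vphi,\vphi)>1$, and Theorem \ref{thm real} applies.
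\end{proof}

\section{Conservative Models and the $C^2$ Threshold}\label{sec threshold}

Both sides of the threshold come from one estimate. For a $C^2$ flow, the temporal distance of a rectangle is controlled by the largest area that it takes along its orbit.

\begin{lemma}\label{lem area}
Let $\Phi$ be generated by a $C^2$ vector field, and let $g\in C^2(M)$. Then
\[|\Delta_g(R)|\lesssim(1+|R|)\max_{-t^-\le t\le t^+}\exp\Big(-\int_{-t^-}^t\lambda^s(\Phi^sx)\,ds-\int_t^{t^+}\lambda^u(\Phi^sx)\,ds\Big).\]
\end{lemma}

\begin{proof}
Let $k_0\le k\le k_1$ be the integers in $[-t^-,t^+]$. Choose smooth transverse disks $D_k$ through $\Phi^kx$ with uniformly bounded geometry. On $D_k$, the rectangle $\Phi^kR$ determines a quadrilateral with corners $x_k,y_k,w_k,z_k$. Let $a_k$ and $b_k$ be the lengths of its stable and unstable sides at $x_k$. By \eqref{eq sides}, $a_kb_k$ is comparable to the exponential in the statement at $t=k$.

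For a $C^2$ function $G$ on $D_k$, put $\square G=G(x_k)-G(y_k)+G(w_k)-G(z_k)$. We claim that
\begin{equation}\label{eq square}
|\square G|\lesssim\|G\|_{C^2}\,a_kb_k.
\end{equation}
The weak foliations cut $C^1$ line fields on $D_k$. Let $V^\theta$ be the flow of a $C^1$ unit vector field $V$ tangent to the unstable one. Parametrize the side $[x_k,y_k]$ by arclength as $c(s)$, and the opposite side as $\hat c(s)=V^{\theta(s)}(c(s))$, where $\theta(s)=O(b_k)$. In coordinates,
\[\hat c'=DV^{\theta}c'+\theta'V=c'+\theta'V+O(b_k).\]
The stable line field is Lipschitz, so the direction of $\hat c'$ is $O(b_k)$-close to that of $c'$. By transversality $\theta'=O(b_k)$, and thus $\hat c'=c'+O(b_k)$. Integrating $dG(\hat c)\hat c'-dG(c)c'$ over $[0,a_k]$ proves \eqref{eq square}.

Let $G_k(p)$ be the integral of $g$ along the orbit from $p\in D_k$ to $D_{k+1}$. These functions are uniformly $C^2$ near the quadrilaterals. Put
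\[\Sigma^s_k=S_g(x_k,y_k)+S_g(w_k,z_k),\qquad\Sigma^u_k=U_g(y_k,w_k)+U_g(z_k,x_k).\]
Then $\Delta_g(R)=\Sigma_k^s+\Sigma_k^u$ for each $k$, and $\Sigma^s_k-\Sigma^s_{k+1}=\square G_k$. Therefore
\[\Delta_g(R)=\Sigma^u_{k_0}+\sum_{k_0\le k<k_1}\square G_k+\Sigma^s_{k_1}.\]
Since $g$ is Lipschitz and $a_{k_0}\asymp b_{k_1}\asymp1$, we have $|\Sigma^u_{k_0}|\lesssim a_{k_0}b_{k_0}$ and $|\Sigma^s_{k_1}|\lesssim a_{k_1}b_{k_1}$. Together with \eqref{eq square}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm volume}]
We know that $\kappa(1;\lambda^s,\lambda^u)>1$. Apply Lemma \ref{lem meet} to $\lambda^s,\lambda^u$ with $\e$ small. By \eqref{eq mono}, the resulting $\vphi$ satisfies $\kappa(1;\vphi,\vphi)>1$. The flow realizing $(1,\vphi,\vphi)$ is conservative and conjugate to $\Phi$.

Now let $\Phi$ be $C^2$ and $1<r<2$. Let $\vphi\in\cP$ be any smooth function with
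\begin{equation}\label{eq L}
L:=\max\{L(\vphi,\lambda^s),L(\vphi,\lambda^u)\}<2/r .
\end{equation}
Such functions exist by Lemma \ref{lem meet}. Take $f_s=f_u=\vphi$. Lemma \ref{lem area} and \eqref{eq compare} give, for $g=1$ and for $g=\vphi$,
\[|\Delta_g(R)|\lesssim(1+|R|)e^{-\vphi(R)/L}\lesssim e^{-r\vphi(R)/2}=\big(a(R)b(R)\big)^{r/2}.\]
For $g=1$ this implies \eqref{eq hyp time}. Also, by \eqref{eq sides} and \eqref{eq compare},
\[|S_\vphi(x,y)|\lesssim d(x,y)\lesssim a(R)^{1/L},\qquad|U_\vphi(x,z)|\lesssim d(x,z)\lesssim b(R)^{1/L}.\]
Since $1/L>r/2>r-1$, these estimates give \eqref{eq hyp space}. By Proposition \ref{prop construct}, the point $(\vphi,\vphi)$ is represented by a conservative $C^r$ flow conjugate to $\Phi$.

Condition \eqref{eq L} persists under small smooth perturbations of $\vphi$ followed by normalization. Such perturbations vary the ratios $\vphi(\gamma_i)/\vphi(\gamma_0)$ independently, for any finite set of distinct periodic orbits $\gamma_0,\dots,\gamma_n$. So the family is infinite-dimensional.
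\end{proof}

\begin{proof}[Proof of Theorem \ref{thm rigid}]
Let $\hat\lambda^s,\hat\lambda^u\in\cP$ be the rates of $\Psi$ composed with $H$. We show that one of them is cohomologous to $\lambda^s$ or to $\lambda^u$.

Suppose not. Then the four functions
\[g_{ij}=\tfrac12\big(\lambda^i+\hat\lambda^j\big),\qquad i,j\in\{s,u\},\]
satisfy $P(-g_{ij})<0$. Let $\vphi$ be given by Lemma \ref{lem meet} for these functions.

The conjugacy sends rectangles to rectangles, preserves $\Delta_1$, and changes $t^\pm$ by bounded amounts. So Lemma \ref{lem area}, applied to $\Phi$ and to $\Psi$, gives two bounds for $|\Delta_1(R)|$. Take their geometric mean. The two maximizing times cut $[-t^-,t^+]$ into at most three intervals. On each of them, the integrand in the exponent is one of the $g_{ij}$. Hence
\[|\Delta_1(R)|\lesssim(1+|R|)e^{-\vphi(R)}.\]
By Lemma \ref{lem vanish}, $\Delta_1\equiv0$. So $\Phi$ is a suspension with constant roof, a contradiction.

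Passing to equilibrium states gives the statement on SRB measures. If $\Psi$ is conservative, then $\hat\lambda^s=\hat\lambda^u$, so $(\Psi,H)$ is the point $(\lambda^s,\lambda^s)$ or $(\lambda^u,\lambda^u)$ of $\cT(\Phi)$. If $\Phi$ is conservative too, all four rates are cohomologous, and Theorem \ref{thm dL} applies.
\end{proof}

\section{Flows with a $C^1$ Strong Foliation}\label{sec C1}

Let $\Phi$ be contact. It preserves the volume $\alpha\wedge d\alpha$, so $\lambda^s$ and $\lambda^u$ define the same element $\lambda$ of $\cP$. By \eqref{eq alpha}, $\Delta_1(R)$ is the integral of $d\alpha$ over the quadrilateral. Since the weak foliations are $C^1$, \eqref{eq sides} gives
\begin{equation}\label{eq contact}
|\Delta_1(R)|\asymp d(x,y)\,d(x,z)\asymp e^{-\lambda(R)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm C1}]
Fix $y\in\cF^{ss}_{\rm loc}(x)$. The holonomy of $\cF^{ss}$ from $\cF^u_{\rm loc}(x)$ to $\cF^u_{\rm loc}(y)$ has the form
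\begin{equation}\label{eq hol}
\Phi^t(z)\longmapsto\Phi^{\,t-\Delta_1(x;y,z)}(hz),\qquad z\in\cF^{uu}_{\rm loc}(x),
\end{equation}
where $h:\cF^{uu}_{\rm loc}(x)\to\cF^{uu}_{\rm loc}(y)$ is the holonomy of $\cF^s$.

The implication (2)$\Rightarrow$(1) is clear.

\smallskip\noindent(1)$\Rightarrow$(3).
By \eqref{eq hol}, $|\Delta_1(R)|\lesssim d(x,z)$ for every rectangle. Apply this to $\Phi^{-t^-}R$ and use \eqref{eq sides}. We obtain
\[|\Delta_1(R)|\lesssim e^{-\lambda^u(R)}.\]
By \eqref{eq diag}, $\kappa(1;\lambda^u,\lambda^u)\ge2$. Let $\Psi$ be the conservative flow realizing $(1,\lambda^u,\lambda^u)$. It is conjugate to $\Phi$ and has the same unstable multipliers. We show that it is contact.

In the coordinates $(\xi,\eta)$ of Proposition \ref{prop construct}, the last estimate says that $|\Delta_1(R)|$ is at most a constant times the area of $R$. An additive function of rectangles with this bound is the integral of a bounded measurable function $\psi$. Since $\alpha_\Psi$ is invariant and equals $1$ on the generator, $\alpha_\Psi-dt$ is a form in $(\xi,\eta)$ alone. By \eqref{eq alpha},
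\[d\alpha_\Psi=\psi(\xi,\eta)\,d\xi\wedge d\eta\]
in the sense of distributions.

Pass to the orientation cover if $M$ is not orientable. There $d\alpha_\Psi=\psi_0\,\iota_Y{\rm vol}$, where $Y$ is the generator, ${\rm vol}$ is the invariant volume form, and $\psi_0$ is a bounded invariant function. Conservative $C^{1+}$ Anosov flows are ergodic, so $\psi_0$ is constant. The constant is not zero, because $\Delta_1\not\equiv0$. Hence $d\alpha_\Psi$ is H\"older and nowhere zero.

\smallskip\noindent(3)$\Rightarrow$(2).
Let $\Psi$ be the contact flow. In $C^{1+}$ coordinates which straighten its weak foliations, its temporal distance is the integral of a H\"older density over a rectangle. It is therefore uniformly $C^{1+}$ in $z$. The holonomies of $\cF^s_\Psi$ are also uniformly $C^{1+}$, so the holonomies \eqref{eq hol} of $\Psi$ are too.

The conjugacy intertwines them with the strong stable holonomies of $\Phi$. By Theorem \ref{thm dL}, it is a uniformly $C^{1+}$ diffeomorphism along weak unstable leaves. So $\cF^{ss}$ has uniformly $C^{1+}$ leaves and holonomies. By Journ\'e's lemma it is a $C^{1+}$ foliation; see \cite[Section 2.1]{GS}.

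\smallskip
Finally, apply \eqref{eq contact} to rectangles based on a periodic orbit $\gamma$, with $|R|\to\infty$. This recovers $\lambda(\gamma)$ from $\Delta_1$. So conjugate contact flows have the same multipliers, and Theorem \ref{thm dL} gives the uniqueness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor contact}]
Write $L_s=L(f_s,\lambda)$ and $L_u=L(f_u,\lambda)$. By Theorem \ref{thm teich}, it is enough to show that
\[\kappa(1;f_s,f_u)=\frac1{L_s}+\frac1{L_u}.\]
From \eqref{eq contact} and \eqref{eq compare},
\[|\Delta_1(R)|\lesssim a(R)^{1/L_s}\,b(R)^{1/L_u}\le\ell(R)^{1/L_s+1/L_u}.\]
This gives the lower bound for $\kappa$.

For the upper bound, take periodic orbits $\gamma_s$ and $\gamma_u$. By transitivity there is a point $x$ asymptotic to $\gamma_s$ in the past and to $\gamma_u$ in the future. Consider rectangles based at $x$ with $a(R)=b(R)=\ell\to0$. Then
\[\lambda^-(R)=\frac{\lambda(\gamma_s)}{f_s(\gamma_s)}\log\frac1\ell+O(1),\qquad\lambda^+(R)=\frac{\lambda(\gamma_u)}{f_u(\gamma_u)}\log\frac1\ell+O(1).\]
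By \eqref{eq contact},
\[\kappa(1;f_s,f_u)\le\frac{\lambda(\gamma_s)}{f_s(\gamma_s)}+\frac{\lambda(\gamma_u)}{f_u(\gamma_u)}.\]
Taking the infimum over $\gamma_s$ and $\gamma_u$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} M. Asaoka. On invariant volumes of codimension-one Anosov flows. \emph{Invent. Math.} 174 (2008).

\bibitem{Bo} R. Bowen. Entropy-expansive maps. \emph{Trans. Amer. Math. Soc.} 164 (1972).

\bibitem{BR} R. Bowen and D. Ruelle. The ergodic theory of Axiom A flows. \emph{Invent. Math.} 29 (1975).

\bibitem{C} E. Cawley. The Teichm\"uller space of an Anosov diffeomorphism of $T^2$. \emph{Invent. Math.} 112 (1993).

\bibitem{CP} M. Ceki\'c and G. Paternain. Resonant forms at zero for dissipative Anosov flows. arXiv:2211.06255.

\bibitem{FO} J. Feldman and D. Ornstein. Semi-rigidity of horocycle flows over compact surfaces of variable negative curvature. \emph{Ergodic Theory Dynam. Systems} 7 (1987).

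\bibitem{FH} T. Fisher and B. Hasselblatt. \emph{Hyperbolic Flows}. European Mathematical Society, 2019.

\bibitem{Gh} \'E. Ghys. D\'eformations de flots d'Anosov et de groupes fuchsiens. \emph{Ann. Inst. Fourier} 42 (1992).

\bibitem{GLRH} A. Gogolev, M. Leguil and F. Rodriguez Hertz. Smooth rigidity for 3-dimensional dissipative Anosov flows. arXiv:2510.23872.

\bibitem{GRH} A. Gogolev and F. Rodriguez Hertz. Smooth rigidity for 3-dimensional volume preserving Anosov flows and weighted marked length spectrum rigidity. arXiv:2210.02295.

\bibitem{GS} R. Gu and Y. Shi. The Teichm\"uller space of a 3-dimensional Anosov flow. arXiv:2602.04249.

\bibitem{Gu} M. Gubinelli. Controlling rough paths. \emph{J. Funct. Anal.} 216 (2004).

\bibitem{Ham} U. Hamenst\"adt. Cocycles, symplectic structures and intersection. \emph{Geom. Funct. Anal.} 9 (1999).

\bibitem{Ha} D. Hart. On the smoothness of generators. \emph{Topology} 22 (1983).

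\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub. \emph{Invariant Manifolds}. Lecture Notes in Math. 583, Springer, 1977.

\bibitem{KH} A. Katok and B. Hasselblatt. \emph{Introduction to the Modern Theory of Dynamical Systems}. Cambridge University Press, 1995.

\bibitem{dL} R. de la Llave. Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems. \emph{Comm. Math. Phys.} 150 (1992).

\bibitem{Ma} T. Marty. Skewed Anosov flows in dimension 3 are Reeb-like. Preprint, 2023.

\bibitem{Mu} J. Munkres. Obstructions to the smoothing of piecewise-differentiable homeomorphisms. \emph{Ann. of Math.} 72 (1960).

\bibitem{Pa} R. Palais. Homotopy theory of infinite dimensional manifolds. \emph{Topology} 5 (1966).

\bibitem{Pl} J. Plante. Anosov flows. \emph{Amer. J. Math.} 94 (1972).

\bibitem{Po} M. Pollicott. $C^r$-rigidity theorems for hyperbolic flows. \emph{Israel J. Math.} 61 (1988).

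\bibitem{Th} W. Thurston. Minimal stretch maps between hyperbolic surfaces. arXiv:math/9801039.

\bibitem{W} P. Walters. \emph{An Introduction to Ergodic Theory}. Springer, 1982.

\end{thebibliography}

\end{document}
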